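\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\def\im{{\rm i}}
\def\<{\langle}
\def\>{\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{Inelastic collision of solitons of nonlinear Schr\"odinger equations via the zeros of their tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for nonlinear Schr\"odinger equations in dimensions one, two and three, the collision of two stable solitons with different frequencies is inelastic whenever the leading term of the nonlinearity at the origin is not an odd power.
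This includes every $L^2$ subcritical pure power except the integrable cubic equation on the line.
The frequencies, the velocities and the impact parameter are otherwise arbitrary, and no Fermi Golden Rule is assumed.
We find the radiation at the zeros produced by the interference of the two tails, long before the solitons meet.
\end{abstract}

\section{Introduction}

In this paper we prove that two colliding ground states of the nonlinear Schr\"odinger equation (NLS) emit radiation.
The asymptotic stability theory of ground states rests on the principle that, outside the integrable case, a localized solution oscillating with two frequencies should radiate.
In that theory the principle is assumed, in the form of the Fermi Golden Rule (FGR); see hypothesis (H7) of Cuccagna and Maeda \cite{CM}.
Here we establish it for collisions, with no hypothesis of this kind.

We work with
\begin{align}\label{NLS}
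\im\partial_tu=-\Delta u+g(|u|^2)u,\qquad u:\R^{1+d}\to\C,\quad 1\le d\le3 .
\end{align}
Here $g\in C^\infty((0,\infty),\R)$, and for some $1<p\le q<\infty$, with $q<5$ if $d=3$,
\begin{align}\label{eq:growth}
|s^ng^{(n)}(s)|\le C_n\big(s^{\frac{p-1}2}+s^{\frac{q-1}2}\big)\quad\text{for all }s>0,\ n\ge0 .
\end{align}
The Cauchy problem is then locally well posed in $H^1(\R^d)$, see \cite[Chapter 4]{Caz}.

We fix $\omega_1,\omega_2>0$. We suppose that near each of them there is a $C^1$ branch $\omega\mapsto\varphi_\omega\in H^1$ of positive radial solutions of
\[
-\Delta\varphi_\omega+\omega\varphi_\omega+g(\varphi_\omega^2)\varphi_\omega=0 .
\]
Set $L_{\omega,-}=-\Delta+\omega+g(\varphi_\omega^2)$ and $L_{\omega,+}=L_{\omega,-}+2g'(\varphi_\omega^2)\varphi_\omega^2$.
For $j=1,2$ we impose the usual conditions for orbital stability:
\begin{itemize}
\item[(H1)] $L_{\omega_j,+}$ has Morse index one, and its kernel is spanned by the $\partial_{x_l}\varphi_{\omega_j}$;
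\item[(H2)] the derivative of $\omega\mapsto\|\varphi_\omega\|_{L^2}^2$ at $\omega_j$ is positive.
\end{itemize}

\begin{remark}
For the pure power $g(s)=-s^{\frac{p-1}2}$ with $1<p<1+4/d$, (H1) and (H2) hold at every frequency \cite{Kwong,Weinstein}. Moreover all $H^1$ solutions are global and bounded in $H^1$.
\end{remark}

Given $\theta_j\in\R$ and $\by_j,\bv_j\in\R^d$ with $\bv_1\ne\bv_2$, we consider the solitons
\begin{align*}
R_j=e^{\im\Theta_j}\varphi_{\omega_j}(x-\by_j-\bv_jt),\qquad
\Theta_j=\theta_j+\tfrac12\bv_j\cdot x+\big(\omega_j-\tfrac14|\bv_j|^2\big)t .
\end{align*}
Their collision is described by a solution $u$ such that, for some $C,\beta>0$,
\begin{align}\label{eq:in}
\|u(t)-R_1(t)-R_2(t)\|_{H^1}\le Ce^{-\beta|t|}\quad\text{for all }t\le0 .
\end{align}

\begin{proposition}[Incoming two-soliton]\label{prop:MM}
For the pure power with $1<p<1+4/d$ there is a solution satisfying \eqref{eq:in}.
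\end{proposition}

\begin{proof}
Reverse time in the main theorem of \cite{MM06}.
\end{proof}

For other nonlinearities see \cite{CLC}, and for uniqueness see \cite{CF}.
The collision is called elastic if $u$ is a sum of solitons also as $t\to+\infty$.
This happens for the cubic NLS on the line \cite{ZS}, and is expected to fail for non-integrable equations, see \cite{Martel}.
Our main result confirms this expectation under an assumption (H3) on the behavior of $g$ at $0$, stated in Section \ref{subsec:tails}.

\begin{theorem}\label{thm:main}
Assume (H1)--(H3), $\omega_1\ne\omega_2$ and $\bv_1\ne\bv_2$.
Let $u\in C(\R,H^1)\cap L^\infty(\R,H^1)$ be a solution of \eqref{NLS} satisfying \eqref{eq:in}. Then
\begin{align}\label{eq:main}
\liminf_{t\to+\infty}\|u(t)\|_{L^2(|x|\ge\sigma t)}>0\quad\text{for every }\sigma>0 .
\end{align}
\end{theorem}

The mass of a finite sum of solitons in $\{|x|\ge\sigma t\}$ tends to $0$ if $\sigma$ is large. So we obtain the following.

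\begin{corollary}\label{cor:power}
Let $g(s)=-s^{\frac{p-1}2}$ with $1\le d\le 3$, $1<p<1+4/d$ and $(d,p)\ne(1,3)$.
If $\omega_1\ne\omega_2$, then the solution in Proposition \ref{prop:MM} does not approach any finite sum of solitons in $L^2$, even along a sequence $t_n\to+\infty$.
In particular, on the line, $p=3$ is the only $L^2$ subcritical power for which such a collision can be elastic.
\end{corollary}

The main feature of Theorem \ref{thm:main} is that it is not perturbative.
For NLS, collisions have been described in asymptotic regimes: fast solitons in \cite{AFS}, one soliton much smaller than the other in \cite{Perelman}, where the small one is shown to split, and slow solitons of equal mass in \cite{Moutinho}.
We know of no earlier proof of inelasticity for NLS without a small parameter.
For the quartic KdV equation, Martel and Merle proved inelasticity for very different and for nearly equal speeds \cite{MM11a,MM11b}, and then for an explicit range of speeds \cite{MM15}.
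They also treated the five dimensional critical wave equation \cite{MM18}.
Our general plan comes from \cite{MM15,MM18}: we never describe the collision itself, and we show that the incoming solution already violates the spatial decay that elasticity would force.
Both halves of this plan need new arguments for NLS.
The decay cannot come from the monotonicity formulas of KdV or from finite speed of propagation, and we get it from a maximum principle.
As for the radiation, it would normally be measured by a coefficient of FGR type, as in \cite{Sigal,SW,CM}.
Such coefficients involve the continuous spectrum of the linearization, and their nonvanishing is known in few cases, see \cite{CMsurvey}.
We look instead between the two solitons, where the solution is small and explicit.
There the coefficient is a value of the Fourier transform of $|z|^{p-1}z$.

\begin{remark}
We do not treat equal frequencies, nor odd values of $p$, such as the cubic--quintic NLS.
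We also do not verify the FGR for the internal modes of a single soliton.
The restriction $d\le3$ comes from an $L^\infty$ bound in Lemma \ref{lem:virial}.
\end{remark}

\subsection{The overlap of the tails and assumption (H3)}\label{subsec:tails}

We write $F(z)=g(|z|^2)z$ and $P=\im\partial_t+\Delta$, so that \eqref{NLS} reads $Pu=F(u)$.
We denote by $DF$ the real differential of $F$, and set $\<f,h\>=\Re\int f\overline h\,dx$ and $p_*=\min(p,2)$.
By \eqref{eq:growth}, for bounded $z$ and all $w\in\C$,
\begin{equation}\label{eq:F}
\begin{gathered}
|D^nF(z)|\lesssim|z|^{p-n}\quad(z\ne0),\\
|F(z+w)-F(z)-DF(z)w|\lesssim|w|^{p_*}+|w|^q .
\end{gathered}
\end{equation}
Our last assumption is:
\begin{itemize}
\item[(H3)] $p$ is not an odd integer, and there are $c_0\ne0$ and $\nu>0$ such that $F(z)=c_0|z|^{p-1}z+O(|z|^{p+\nu})$ as $z\to0$.
\end{itemize}

Let $\mu_j=\sqrt{\omega_j}$. Standard ODE asymptotics give $|\nabla^n\varphi_{\omega_j}|\lesssim\varphi_{\omega_j}$ for all $n$, and
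\begin{align}\label{eq:tail}
\varphi_{\omega_j}(r)=c_jr^{-\frac{d-1}2}e^{-\mu_jr}(1+\epsilon_j(r)),\qquad c_j>0,
\end{align}
where $\epsilon_j$ and all its derivatives tend to $0$ as $r\to\infty$.
Theorem \ref{thm:main} is invariant under Galilean transformations and rotations. So we may assume
\begin{align}\label{eq:frame}
\bv_1=\frac\alpha{\mu_1}e_1,\quad \bv_2=-\frac\alpha{\mu_2}e_1,\qquad
\alpha:=\frac{\mu_1\mu_2}{\mu_1+\mu_2}v,\quad v:=|\bv_1-\bv_2| .
\end{align}
In this frame, as $t\to-\infty$, the two tails have the same size near $x=0$. This size is $e^{-\alpha|t|}$, up to a power of $|t|$.
We set
\[
R=R_1+R_2,\qquad \eta=u-R,\qquad \mathcal R=F(R)-F(R_1)-F(R_2),
\]
so that
\begin{align}\label{eq:eta}
P\eta=F(R+\eta)-F(R)+\mathcal R .
\end{align}
Our first proposition says that $\eta$ is much smaller than the tails at the point where they meet.

\begin{proposition}\label{prop:rate}
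There is $\delta>0$ such that $\|\eta(t)\|_{H^1}\lesssim e^{-(1+\delta)\alpha|t|}$ for $t\le0$.
\end{proposition}

\subsection{Decay of non-radiating solutions}

The second proposition is the only place where we follow the solution through the collision.

\begin{proposition}\label{prop:decay}
Let $u$ be as in Theorem \ref{thm:main}, and suppose that \eqref{eq:main} fails for some $\sigma>0$.
Then there is $c>0$ such that, for $S\ge1$,
\[
\sup_{-S\le t\le0}\|u(t)\|_{L^2(|x|\ge2S^2)}\lesssim e^{-cS}.
\]
\end{proposition}

The theorem then follows from a computation near a time $t=-T\ll0$.
Since $\omega_1\ne\omega_2$, the relative phase of the two tails rotates, and $R$ has zeros near $x=0$.
By (H3), $F(R)$ is singular at these zeros, and so it emits waves of very high frequency.
These waves travel so fast that they would immediately contradict Proposition \ref{prop:decay}.

\section{Proof of Proposition \ref{prop:rate}}

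We use the localized energy method of \cite{MM06,MMT}, keeping track of the exponents.
In this section $t\le0$ and $|t|$ is large. We may assume $\beta\le\alpha$, and we set
\[
A(t)=\sup_{t'\le t}e^{\beta|t'|}\|\eta(t')\|_{H^1}<\infty .
\]

\begin{lemma}\label{lem:res}
There is $\delta_0>0$ such that $\|\mathcal R(t)\|_{H^1}\lesssim e^{-(1+\delta_0)\alpha|t|}$.
\end{lemma}

\begin{proof}
Let $m$ and $M$ be the smaller and the larger of $|R_1|,|R_2|$.
By \eqref{eq:F} and $|\nabla R_j|\lesssim|R_j|$ we have $|\mathcal R|+|\nabla\mathcal R|\lesssim M^{p-1}m$.
Put $\vartheta=\mu_2/(\mu_1+\mu_2)$. The two centers are at distance $v|t|+O(1)$, so \eqref{eq:tail} gives $|R_1|^\vartheta|R_2|^{1-\vartheta}\lesssim e^{-\alpha|t|}$.
Choose $\delta_0\le\frac{p-1}2$ with $(1+\delta_0)\max(\vartheta,1-\vartheta)\le1$. Then
\[
M^{\delta_0}m\le\big(|R_1|^\vartheta|R_2|^{1-\vartheta}\big)^{1+\delta_0}.
\]
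The remaining factor $M^{p-1-\delta_0}$ is bounded in $L^2$.
\end{proof}

Write $\eta=e^{\im\Theta_j}(f_j+\im h_j)(t,x-\by_j-\bv_jt)$ with $f_j,h_j$ real.
Let $\Lambda(t)$ be the sum, over $j$ and $l$, of the absolute values of
\[
\<f_j,\varphi_{\omega_j}\>,\quad \<h_j,\partial_{x_l}\varphi_{\omega_j}\>,\quad \<f_j,x_l\varphi_{\omega_j}\>,\quad \<h_j,\partial_\omega\varphi_{\omega_j}\> .
\]

\begin{lemma}\label{lem:Lambda}
For some $c>0$, $\Lambda(t)\lesssim e^{-(1+\delta_0)\alpha|t|}+A(t)e^{-(\beta+c)|t|}$.
\end{lemma}

\begin{proof}
By \eqref{eq:eta}, we have $\partial_tf_j=L_{\omega_j,-}h_j$ and $\partial_th_j=-L_{\omega_j,+}f_j$ up to three errors. They come from $\mathcal R$, from $(DF(R)-DF(R_j))\eta$, and from the remainder in \eqref{eq:F}.
Tested against the exponentially decaying functions above, they are bounded by
\[
\|\mathcal R\|_{L^2}+e^{-c|t|}\|\eta\|_{H^1}+\|\eta\|_{H^1}^{p_*}\lesssim e^{-(1+\delta_0)\alpha|t|}+A(t)e^{-(\beta+c)|t|},
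\]
where we used \eqref{eq:in} and decreased $c$. Now recall
\[
L_{\omega,-}\varphi_\omega=0,\quad L_{\omega,+}\partial_{x_l}\varphi_\omega=0,\quad L_{\omega,-}(x_l\varphi_\omega)=-2\partial_{x_l}\varphi_\omega,\quad L_{\omega,+}\partial_\omega\varphi_\omega=-\varphi_\omega .
\]
We integrate from $-\infty$, first for the first two scalar products and then for the last two.
\end{proof}

Let $\varepsilon>0$ be small. Let $\chi_1$ be a smooth function of $x_1/|t|$ with values in $[0,1]$, equal to $1$ for $x_1\le-\varepsilon|t|$ and to $0$ for $x_1\ge\varepsilon|t|$. Set $\chi_2=1-\chi_1$ and
\[
\mathsf c=\sum_j\chi_j\big(\omega_j+\tfrac14|\bv_j|^2\big),\qquad \mathsf b=\sum_j\chi_j\bv_j .
\]
With $G(z)=\frac12\int_0^{|z|^2}g(s)\,ds$ and $\mathcal Q=G(R+\eta)-G(R)-\Re(F(R)\overline\eta)$, we define
\[
\mathcal H(t)=\int\Big(\frac12|\nabla\eta|^2+\mathcal Q+\frac12\mathsf c|\eta|^2-\frac12\mathsf b\cdot\Im(\overline\eta\nabla\eta)\Big)dx .
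\]

\begin{lemma}\label{lem:H}
If $\varepsilon$ is small, then for some $\delta\in(0,\delta_0)$,
\begin{align}
\|\eta\|_{H^1}^2&\lesssim|\mathcal H|+\Lambda^2,\label{eq:coer}\\
|\dot{\mathcal H}|&\lesssim|t|^{-1}\|\eta\|_{H^1}^2+e^{-2(1+\delta)\alpha|t|}.\label{eq:Hdot}
\end{align}
\end{lemma}

\begin{proof}
By (H1) and (H2), $\<L_{\omega_j,+}f_j,f_j\>+\<L_{\omega_j,-}h_j,h_j\>\ge c\|\eta\|_{H^1}^2-C\Lambda^2$, see \cite{Weinstein}.
Up to $o(\|\eta\|_{H^1}^2)$, the functional $2\mathcal H$ is quadratic.
It reduces to the $j$th of these forms in a ball of radius $c|t|$ around the $j$th center. Away from the two centers it is a convex combination of positive definite forms.
A quadratic partition of unity at scale $|t|$ then gives \eqref{eq:coer}, as in \cite{MM06,MMT}.

For \eqref{eq:Hdot}, set $\mathcal N=F(R+\eta)-F(R)$ and $\mathcal N_2=\mathcal N-DF(R)\eta$, so that $\partial_t\eta=\im(\Delta\eta-\mathcal N-\mathcal R)$.
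With the dot denoting the real scalar product in $\C$, we have the pointwise identities
\[
\mathcal N\cdot\im\eta+\mathcal N_2\cdot\im R=0,\qquad \partial\mathcal Q=\mathcal N\cdot\partial\eta+\mathcal N_2\cdot\partial R .
\]
The first follows from gauge invariance, and in the second $\partial$ is any derivative in $(t,x)$.
All derivatives of $\mathsf b$ and $\mathsf c$ are $O(|t|^{-1})$.
Therefore, differentiating $\mathcal H$, with the usual regularization for $H^1$ solutions,
\[
\dot{\mathcal H}=\<\mathcal N_2,Y\>+O\big(|t|^{-1}\|\eta\|_{H^1}^2+\|\mathcal R\|_{H^1}\|\eta\|_{H^1}\big),\qquad Y=\partial_tR+\mathsf b\cdot\nabla R-\im\mathsf cR .
\]
Since $\partial_tR_j+\bv_j\cdot\nabla R_j=\im(\omega_j+\frac14|\bv_j|^2)R_j$, we have $|Y|\lesssim\sum_j(1-\chi_j)|R_j|$.
By \eqref{eq:frame}, $\|Y\|_{L^2\cap L^\infty}\lesssim e^{-(1-C\varepsilon)\alpha|t|}$. So \eqref{eq:F} gives
\[
|\<\mathcal N_2,Y\>|\lesssim e^{-(1-C\varepsilon)\alpha|t|}\|\eta\|_{H^1}^{p_*}.
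\]
If $p\ge2$, this is $O(|t|^{-1}\|\eta\|_{H^1}^2)$.
If $p<2$, Young's inequality bounds it by
\[
|t|^{-1}\|\eta\|_{H^1}^2+|t|^C\exp\Big(-2\frac{1-C\varepsilon}{2-p}\alpha|t|\Big),
\]
and $\frac{1-C\varepsilon}{2-p}>1$ for $\varepsilon$ small.
Finally, $\|\mathcal R\|_{H^1}\|\eta\|_{H^1}\le|t|^{-1}\|\eta\|_{H^1}^2+|t|\|\mathcal R\|_{H^1}^2$, and we apply Lemma \ref{lem:res}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
We integrate \eqref{eq:Hdot} from $-\infty$ and use \eqref{eq:coer} and Lemma \ref{lem:Lambda}. This gives
\[
e^{2\beta|t|}\|\eta(t)\|_{H^1}^2\lesssim|t|^{-1}A(t)^2+e^{2(\beta-(1+\delta)\alpha)|t|}.
\]
The right hand side is increasing in $t$, so it also bounds $A(t)^2$.
For $|t|$ large we absorb its first term, and we conclude by $\|\eta(t)\|_{H^1}\le A(t)e^{-\beta|t|}$.
\end{proof}

\section{Proof of Proposition \ref{prop:decay}}

Increasing $\sigma$, we may assume $\sigma>\max_j|\bv_j|$. Let $t_n\to+\infty$ be such that $\|u(t_n)\|_{L^2(|x|\ge\sigma t_n)}\to0$.
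We estimate the mass in half-spaces $\{x_1\ge y\}$. The normalization \eqref{eq:frame} plays no role here, so the same proof applies to the other coordinate half-spaces.
Set $M_0=\|u\|_{L^2}^2$ and
\[
\Phi_0(t,y)=\int(x_1-y)_+|u(t,x)|^2dx .
\]

\begin{lemma}\label{lem:ends}
The function $\Phi_0$ is finite. Moreover,
\[
\Phi_0(t,\sigma|t|)\lesssim e^{-c|t|}\quad(t\le0),\qquad \Phi_0(t_n,\sigma t_n)=o(t_n).
\]
\end{lemma}

\begin{proof}
For bounded Lipschitz weights $\mathsf a(t,x_1)$,
\begin{align}\label{eq:mass}
\frac d{dt}\int\mathsf a|u|^2=\int\partial_t\mathsf a\,|u|^2+2\partial_1\mathsf a\,\Im(\overline u\partial_1u).
\end{align}
Take $\mathsf a=\min((x_1+\sigma t)_+,N)$.
By \eqref{eq:in}, $\|u(t)\|_{H^1(x_1\ge\sigma|t|)}^2\lesssim e^{-c|t|}$ for $t\le0$.
Integrating from $-\infty$ and letting $N\to\infty$, we get the first bound.
By the same truncation, $\Phi_0$ is finite everywhere and $|\partial_t\Phi_0(t,y)|\lesssim\|u(t)\|_{L^2(x_1\ge y)}$.

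Let $N>\sigma$. With a cutoff at scale $Nt_n$, \eqref{eq:mass} gives
\[
\sup_{0\le t\le t_n}\|u(t)\|_{L^2(x_1\ge Nt_n)}^2\lesssim N^{-1}+o(1).
\]
Hence $\Phi_0(t_n,Nt_n)\lesssim(N^{-1/2}+o(1))t_n$. Since
\[
\Phi_0(t_n,\sigma t_n)\le Nt_n\|u(t_n)\|_{L^2(x_1\ge\sigma t_n)}^2+\Phi_0(t_n,Nt_n),
\]
we conclude by letting first $n\to\infty$ and then $N\to\infty$.
\end{proof}

For free particles, $\Phi_0$ would be convex along straight lines.
For \eqref{NLS} the virial identity has an error, which is not integrable in time if a cluster of mass stays on the line.
In $N$-body scattering such clusters are avoided by Graf's vector field \cite{Graf}.
Here we compare $\Phi_0$ with a barrier, and we use the virial identity only at a point of contact, where the density is automatically small.

Fix $S\ge1$. All constants below are independent of $S$. For $t\ge-S$ let
\[
\ell=1+S+t,\qquad h=\sqrt\ell .
\]
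Take an even function $K\in C_c^\infty(-1,1)$ with $K\ge0$ and $\int K=1$. Let $k=K*(\cdot)_+$, so that $k''=K$ and $k(z)=z_+$ for $|z|\ge1$. We set
\[
\Phi(t,y)=\int h\,k\Big(\frac{x_1-y}h\Big)|u|^2dx,\qquad m(t,y)=\int_{|x_1-y|\le2h}|u|^2dx .
\]
Notice that $\Phi_0(t,y)\le\Phi(t,y)\le\Phi_0(t,y-h)$.

\begin{lemma}\label{lem:virial}
There are $\theta\in(0,1)$ and a function $\Gamma(t)\ge1$ with $\sup_\tau\int_\tau^{\tau+1}\Gamma<\infty$ such that the following holds.
For any affine function $y(t)$, the function $\Phi(t,y(t))$ is $C^2$ and, with $m=m(t,y(t))$,
\begin{align}\label{eq:virial}
\frac{d^2}{dt^2}\Phi(t,y(t))\ge-C\min\big(1,\ \ell^{-3/2}m+\ell^{-1/2}m^{1+2\theta}\Gamma(t)\big).
\end{align}
\end{lemma}

\begin{proof}
Let $z=(x_1-y(t))/h$ and $\Pi(s)=sg(s)-\int_0^sg$.
The virial identity for the weight $\mathsf a=hk(z)$ reads
\begin{align*}
\frac{d^2}{dt^2}\int\mathsf a|u|^2
&=\int\big(\partial_t^2\mathsf a-\partial_1^4\mathsf a\big)|u|^2+4\partial_t\partial_1\mathsf a\,\Im(\overline u\partial_1u)+\partial_1^2\mathsf a\,\big(4|\partial_1u|^2+2\Pi(|u|^2)\big)\\
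&=\int\frac Kh\big|2\partial_1u-\im(\dot y+z\dot h)u\big|^2+\Big(\ddot h(k-zk')-\frac{K''}{h^3}\Big)|u|^2+\frac{2K}h\Pi(|u|^2).
\end{align*}
The first term is nonnegative.
The function $k-zk'$ is supported in $[-1,1]$, so the second term is $O(\ell^{-3/2}m)$.
The third term is $O(1)$, since $u$ is bounded in $H^1$.

For a better bound on the third term, take $\varrho=2$ if $d=1$, and $\varrho$ slightly larger than $d$ if $d=2,3$.
Then the admissible exponent $\gamma$, given by $\frac2\gamma=d(\frac12-\frac1\varrho)$, satisfies $\gamma\ge q-1$.
By the local theory \cite[Chapter 4]{Caz}, $u$ is bounded in $L^\gamma((\tau,\tau+1),W^{1,\varrho})$ uniformly in $\tau$.
So we can take $\Gamma=(1+\|u\|_{W^{1,\varrho}})^{q-1}$.
The Gagliardo--Nirenberg inequality on unit cubes gives, for some $c\in(0,1)$,
\[
\|u\|_{L^\infty(|z|\le1)}\lesssim m^{c/2}\|u\|_{W^{1,\varrho}}^{1-c}.
\]
Thus $|\Pi(|u|^2)|\lesssim|u|^{p+1}+|u|^{q+1}\lesssim m^{2\theta}\Gamma|u|^2$ for $|z|\le1$, if $\theta$ is small.
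\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Let $f(z)=2M_0\log(1+e^{-z})$. We have
\[
2M_0(-z)_+\le f\le2M_0e^{-z},\qquad |f'''|\le f''\le-f'\le2M_0 .
\]
With a constant $C_0$ to be fixed, define $\lambda(t)$ by
\[
\lambda(-S)=\sigma S+1,\qquad \dot\lambda(t)=\sigma+1+C_0\int_t^\infty\ell^{-1-\theta}\Gamma\,dt' .
\]
Then $\dot\lambda$ is bounded and $\lambda-h\ge\sigma|t|$ for $t\ge-S$. We set
\[
B(t,y)=\ell f\Big(\frac{y-\lambda}\ell\Big),\qquad D(t)=\sup_{y\in\R}\big(\Phi(t,y)-B(t,y)\big).
\]
Since $\Phi(t,y)\le\Phi_0(t,\lambda-h)+M_0(\lambda-y)_+$, and since $\Phi-B\to0$ as $y\to+\infty$,
\begin{align}\label{eq:D}
0\le D(t)\le\Phi_0(t,\sigma|t|).
\end{align}
Also $\Phi-B\to-\infty$ as $y\to-\infty$, so the supremum is attained when $D(t)>0$.

\emph{1st step: $D$ is convex.}
For an affine $y(t)$ and $z=(y-\lambda)/\ell$ we have, almost everywhere,
\begin{align}\label{eq:B}
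\frac{d^2}{dt^2}B(t,y(t))=\frac{f''(z)}\ell(\dot y-\dot\lambda-z)^2-C_0|f'(z)|\,\ell^{-1-\theta}\Gamma .
\end{align}
Taking $y$ constant in \eqref{eq:virial} and \eqref{eq:B}, we get $\partial_t^2(\Phi-B)\ge-C$. Hence $D+Ct^2$ is convex.
The singular part of the measure $\ddot D$ is then nonnegative, and it is enough to show $\ddot D\ge0$ almost everywhere.

Consider a time $t$ at which $D$ has a second order expansion, $\Gamma(t)<\infty$, and $\dot\lambda$ has derivative $-C_0\ell^{-1-\theta}\Gamma$.
If $D(t)=0$, then $t$ is a minimum point and $\ddot D(t)\ge0$.
Otherwise let $y$ be a maximum point of $\Phi(t,\cdot)-B(t,\cdot)$, and let $z=(y-\lambda)/\ell$.
The second difference of $\Phi$ at $y$ with step $4h$ is at most that of $B$.
The function $\partial_y^2\Phi$ is the density $\int|u|^2dx_2\cdots dx_d$ averaged over distances at most $h$. Therefore
\[
h\,m(t,y)\le\Phi(t,y+4h)-2\Phi(t,y)+\Phi(t,y-4h)\lesssim h^2\ell^{-1}f''(z),
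\]
where we used $h\le\ell$ and $|f'''|\le f''$. Thus $m(t,y)\lesssim\ell^{-1/2}f''(z)$.

Now consider the straight line through $(t,y)$ with slope $\dot\lambda(t)+z$.
By \eqref{eq:virial} and \eqref{eq:B}, the second derivative of $\Phi-B$ along this line, at time $t$, is at least
\[
-C_1\ell^{-1-\theta}\Gamma f''(z)+C_0\ell^{-1-\theta}\Gamma|f'(z)|,
\]
with $C_1$ independent of $C_0$. This is nonnegative if we fix $C_0=C_1$.
Along the line $\Phi-B\le D$, with equality at time $t$. Hence $\ddot D(t)\ge0$.

\emph{2nd step.}
By \eqref{eq:D} and Lemma \ref{lem:ends}, $D(t_n)=o(t_n)$. A convex function with this property is nonincreasing.
So $D(t)\le D(-S)\lesssim e^{-cS}$.
For $-S\le t\le0$ we have $\ell\le2S$ and $\lambda\lesssim S$. Therefore
\[
\|u(t)\|_{L^2(x_1\ge S^2+1)}^2\le\Phi_0(t,S^2)\le B(t,S^2)+D(t)\lesssim e^{-c'S}.
\]
For $S$ large, the $2d$ half-spaces $\{\pm x_l\ge S^2+1\}$ cover $\{|x|\ge2S^2\}$.
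\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Suppose that \eqref{eq:main} fails. We work at times $t=-T+s$ with $|s|\le1$ and $T\to\infty$, and we set
\[
a=e^{-\alpha T},\qquad X=2T^4 .
\]
Decreasing $\delta$, we assume $\delta\le\min(\nu,\mu_1/\mu_2,\mu_2/\mu_1)$.
Propositions \ref{prop:rate} and \ref{prop:decay}, the latter with $S=T^2$, give
\begin{align}\label{eq:two}
\|\eta(t)\|_{H^1}\lesssim a^{1+\delta},\qquad \|u(t)\|_{L^2(|x|\ge X)}\lesssim e^{-cT^2}.
\end{align}

We first describe $R$ near the origin.
Write $x=(x_1,\sqrt T\xi)$ with $\xi\in\R^{d-1}$; the variable $\xi$ is absent if $d=1$.
Let $r_j=|x-\by_j-\bv_jt|$. By \eqref{eq:frame},
\[
\mu_jr_j=\alpha(T-s)-(-1)^j\mu_jx_1+\frac{\omega_j}{2\alpha}|\xi|^2+\text{const}+o(1),
\]
where $o(1)$ is in $C^\infty_{\rm loc}$ with respect to $(s,x_1,\xi)$. Moreover,
\[
\Theta_2-\Theta_1=\theta_2-\theta_1-\frac v2x_1+\Omega t,\qquad \Omega=(\omega_2-\omega_1)\Big(1+\frac{\alpha^2}{4\omega_1\omega_2}\Big)\ne0 .
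\]
By \eqref{eq:tail}, $\log|R_2/R_1|$ converges as $T\to\infty$. After a fixed translation in $x_1$, we may assume that its limit vanishes at $x=0$.
We let $T\to\infty$ along the progression $\theta_2-\theta_1-\Omega T\in\pi+2\pi\Z$. Then
\[
R=R_1(1-e^\psi),\qquad \psi:=\log\Big|\frac{R_2}{R_1}\Big|+\im\Big(\Omega s-\frac v2x_1\Big),
\]
and, in $C^\infty_{\rm loc}$,
\begin{align}\label{eq:psi}
\psi\to(\mu_1+\mu_2)x_1+\frac{\omega_1-\omega_2}{2\alpha}|\xi|^2+\im\Big(\Omega s-\frac v2x_1\Big).
\end{align}
Similarly, up to a constant phase, $T^{\frac{d-1}2}a^{-1}R_1$ converges in $C^\infty_{\rm loc}$ to a function without zeros.

We will test the equation against a free wave of frequency
\begin{align}\label{eq:kappa}
\kappa=a^{-\delta/(2p+d+5)} .
\end{align}
It travels along the $x_e$ axis, where $e=1$ if $d=1$, and $e=2$ if $d\ge2$. In the latter case it passes between the two solitons without meeting them.
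Fix $\zeta\in C_c^\infty(-\varepsilon_0,\varepsilon_0)$ with $\zeta(0)=1$, where $\varepsilon_0<1/2$ and $(|\Omega|+v)\varepsilon_0\le1$. For $d=1,2,3$ respectively, let
\[
b_0=\zeta(s),\qquad b_0=\zeta(s)\zeta(x_1),\qquad b_0=\zeta(s)\zeta(x_1)\zeta(x_3/\sqrt T).
\]
Define $b_{n+1}$ by $2\im\partial_eb_{n+1}=-Pb_n$ and $b_{n+1}|_{x_e=0}=0$.
Then $b_n$ is a polynomial in $x_e$ of degree at most $n$. Its coefficients are supported in $\operatorname{supp}b_0$ and have bounded derivatives.
For $J\in\N$ we set
\[
Z=e^{\im(\kappa x_e-\kappa^2t)}\sum_{n=0}^J\kappa^{-n}b_n,\qquad\text{so that}\qquad PZ=\kappa^{-J}e^{\im(\kappa x_e-\kappa^2t)}Pb_J .
\]
Let $\chi_0\in C_c^\infty(-2,2)$ be equal to $1$ on $[-1,1]$. Put $\chi=\chi_0(x)$ if $d=1$, and $\chi=\chi_0(x_2/X)$ if $d\ge2$. We will estimate in two ways the integral
\[
\mathcal I=\iint|R|^{p-1}R\,\chi\overline Z\,dxdt .
\]
Below, the constants $C$ may depend on $J$.

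\begin{proposition}\label{prop:up}
For $T$ large, $|\mathcal I|\le T^C(\kappa a^{p+\delta}+\kappa^{-J})$.
\end{proposition}

\begin{proposition}\label{prop:low}
For $T$ large, $|\mathcal I|\ge T^{-C}a^p\kappa^{-2p-d-3}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:kappa}, $\kappa a^{p+\delta}=a^p\kappa^{-2p-d-4}$. Fix $J$ so that $\kappa^{-J}\le a^{p+\delta}$.
The two propositions give $\kappa\le T^C$. This is false, since $\kappa$ grows exponentially in $T$.
\end{proof}

It remains to prove Propositions \ref{prop:up} and \ref{prop:low}.

\subsection{Upper bound in the absence of radiation}

For $d=1$ a wave cannot avoid the solitons. We need to know that they neither produce nor absorb high frequencies.

\begin{lemma}\label{lem:1d}
Let $d=1$ and $I=\{|s|<1/2\}$. On $I\times\{1\le|x|\le2\}$ we can write $u=u_0+u_1$ with
\[
\sup_x\|u_0(\cdot,x)\|_{H^J(I)}\le T^C,\qquad \sup_x\|u_1(\cdot,x)\|_{L^2(I)}\le T^Ca^{p+\delta}.
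\]
\end{lemma}

\begin{proof}
We consider $x>0$, the other side being symmetric. Let $x_+=2\alpha T/\mu_2$, so that the second soliton is centered near $x_+/2$.
By \eqref{eq:tail} and \eqref{eq:psi}, for $|s|\le1$ and $T$ large,
\begin{align*}
&|R_1|\lesssim a\lesssim|R_2|,\quad |R_2|\ge(1+c)|R_1|&&\text{for }\tfrac14\le x\le x_++1,\\
&|R_1|\lesssim a^{1+\delta},\quad |R_2|\lesssim a&&\text{for }x\ge x_+ .
\end{align*}
In particular, in the first region $|R|\sim|R_2|$ and $|R|\ge c_1a$ for some $c_1>0$.
Set $W=\eta/a$. By \eqref{eq:two} and interpolation, $|W|\lesssim a^\delta$ everywhere, and $|W|\lesssim e^{-cT^2}$ for $x\ge X$.

Let $\chi_+(x)$ be a cutoff equal to $1$ for $x\le x_+$ and to $0$ for $x\ge x_++1$. Define
\[
\mathcal M(t,x,w)=\frac{\chi_+(x)}a\Big(\chi_0\Big(\frac{4|w|}{c_1}\Big)\big(F(R+aw)-F(R)\big)+\mathcal R\Big).
\]
We use \eqref{eq:F} and $|\partial_t^nR_j|\lesssim|R_j|$. In the first region they give $|\partial_t^n\mathcal R|\lesssim|R_2|^{p-1}|R_1|\lesssim a$.
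They also show that all derivatives of $\mathcal M$ in $(t,w)$ are bounded, uniformly in $x\ge\frac14$ and $T$.
For $x\ge x_+$ the right hand side of \eqref{eq:eta} is $O(a^{p+\delta})$. Hence
\begin{align}\label{eq:W}
PW=\mathcal M(t,x,W)+O(a^{p-1+\delta})\quad\text{for }x\ge\tfrac14 .
\end{align}

We say that a function on a rectangle $I'\times[x',2X]$ is of class $\mathcal W^n$ if it is the sum of a term bounded by $T^C$ in $L^\infty_xH^n_t$ and a term bounded by $T^Ca^{p-1+\delta}$ in $L^\infty_xL^2_t$.
Clearly $W$ is of class $\mathcal W^0$ on $\{|s|<1\}\times[\frac14,2X]$.
Suppose that $W=W_0+W_1$ is of class $\mathcal W^n$ on $I'\times[x',2X]$, with $n\in\frac12\Z$, $n\geq 0$.
We claim that $W$ is of class $\mathcal W^{n+1/2}$ on $I''\times[x'+2\varepsilon,2X]$, for any fixed $I''\Subset I'$ and $\varepsilon>0$.
The lemma follows by applying the claim $2J$ times, since $u=R+aW$.

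We have $\mathcal M(t,x,W)=\mathcal M(t,x,W_0)+O(|W_1|)$, and $\mathcal M(t,x,W_0)$ is bounded by $T^C$ in $L^\infty_xH^n_t$.
Indeed, for $n\le1$ this follows from the Lipschitz bound, and for $n>1$ from the usual composition estimate.
So $PW$ is of class $\mathcal W^n$, by \eqref{eq:W}.

Let $\zeta_1\in C_c^\infty(I')$ be equal to $1$ on $I''$. Let $\zeta_2\in C_c^\infty(x',2X)$ be equal to $1$ on $[x'+\varepsilon,X]$, with bounded derivatives. Then $V=\zeta_1(t)\zeta_2(x)W$ satisfies
\begin{align}\label{eq:V}
PV=\big[\zeta_1\zeta_2PW+\im\zeta_1'\zeta_2W\big]+\zeta_1\big[2\partial_x(\zeta_2'W)-\zeta_2''W\big].
\end{align}
Let $\widehat V(\tau,x)=\int e^{\im\tau t}V\,dt$. The frequencies $|\tau|\le1$ contribute a term bounded in every $L^\infty_xH^n_t$.
For $|\tau|>1$ we use that $\widehat V(\tau,\cdot)$ has compact support. Thus $\widehat V=E_\tau*\widehat{PV}$, where $E_\tau$ is the following fundamental solution of $\partial_x^2+\tau$:
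\[
E_\tau(x)=-\mathbf 1_{x<0}\frac{\sin(\sqrt\tau x)}{\sqrt\tau}\quad(\tau>1),\qquad
E_\tau(x)=-\frac{e^{-\sqrt{|\tau|}|x|}}{2\sqrt{|\tau|}}\quad(\tau<-1).
\]
Since $|E_\tau|\le|\tau|^{-1/2}$, Minkowski's inequality shows that the first bracket in \eqref{eq:V} contributes a term of class $\mathcal W^{n+1/2}$.
The second bracket is supported in $[x',x'+\varepsilon]\cup[X,2X]$.
For $x\ge\varepsilon$ we have $|E_\tau|+|E_\tau'|\le e^{-\varepsilon\sqrt{|\tau|}}$. So the part on the left contributes, for $x\ge x'+2\varepsilon$, a term bounded in every $L^\infty_xH^n_t$.
The part on the right contributes $O(Xe^{-cT^2})$ in $L^\infty_xL^2_t$, because $|E_\tau|+|E_\tau'|\le2$.
Since $W$ is negligible for $x\ge X$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:up}]
The support of $\chi Z$ has measure at most $T^C$. On it $|Z|\lesssim1$, and $|R_j|\lesssim a$ because $x_1$ is bounded.
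Hence, by \eqref{eq:growth} and (H3),
\[
\big|F(u)-c_0|R|^{p-1}R\big|\lesssim a^{p-1}|\eta|+|\eta|^p+|\eta|^q+a^{p+\nu}
\]
on this support. By \eqref{eq:two} and the H\"older and Sobolev inequalities, the integral of the right hand side is at most $T^Ca^{p+\delta}$.
Using $Pu=F(u)$, we obtain
\[
c_0\mathcal I=\iint u\,\chi\overline{PZ}+\iint u\,\overline{[\Delta,\chi]Z}+O(T^Ca^{p+\delta}).
\]
The first integral is $O(T^C\kappa^{-J})$.
If $d\ge2$, the second is supported in $|x|\ge X$, and so it is $O(T^C\kappa e^{-cT^2})$ by \eqref{eq:two}.
If $d=1$, it is supported in $I\times\{1\le|x|\le2\}$, and we use Lemma \ref{lem:1d}.
The term $u_1$ contributes $O(T^C\kappa a^{p+\delta})$.
The term $u_0$ contributes $O(T^C\kappa^{1-2J})$, after $J$ integrations by parts in $t$.
\end{proof}

\subsection{Radiation emitted by a zero}

The next lemma takes the place of the FGR. We identify $\C$ with $\R^2$.

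\begin{lemma}\label{lem:zero}
Assume that $p>1$ is not an odd integer, and let $\mathbb D$ be a closed disc centered at $0$.
Let $A_n$ be bounded in $C^\infty(\C)$ and supported in $\mathbb D$, with $\liminf|A_n(0)|>0$.
Let $\phi_n$ be real functions converging in $C^\infty(\mathbb D)$ to a linear function $\phi\ne0$, and let $\lambda_n\to\infty$. Then
\[
\liminf_{n\to\infty}\lambda_n^{p+2}\Big|\int_\C|z|^{p-1}z\,A_n(z)e^{\im\lambda_n\phi_n(z)}dz\Big|>0 .
\]
\end{lemma}

\begin{proof}
We may assume that $\phi_n(0)=0$ and, passing to a subsequence, that $A_n(0)\to A_*\ne0$. After rescaling, the quantity to estimate is
\[
\int_\C|z|^{p-1}z\,A_n(z/\lambda_n)e^{\im\lambda_n\phi_n(z/\lambda_n)}dz .
\]
We insert a smooth dyadic partition of unity.
The gradient of the phase is bounded from below. So repeated integration by parts shows that the piece with $|z|\sim2^l$, $l\ge1$, is $O(2^{-l})$ uniformly in $n$.
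We can then pass to the limit in each piece.
The limit is $A_*$ times the value of the Fourier transform of $|z|^{p-1}z$ at the point $-\nabla\phi\ne0$.
Now $|z|^{p-1}z=\frac2{p+1}\partial_{\overline z}|z|^{p+1}$. Away from the origin, the Fourier transform of $|z|^{p+1}$ on $\R^2$ at the point $w$ is
\[
2^{p+3}\pi\,\frac{\Gamma(\frac{p+3}2)}{\Gamma(-\frac{p+1}2)}\,|w|^{-p-3},
\]
where $\Gamma$ is now Euler's function. This vanishes only when $\frac{p+1}2$ is an integer.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
We write $\mathcal I=\mathcal I_1+\mathcal I_2$, inserting $\chi_0(|\psi|)$ in $\mathcal I_1$ and $1-\chi_0(|\psi|)$ in $\mathcal I_2$.

We begin with $\mathcal I_2$. On the support of $\chi Z$ we have $|\Im\psi|\le1$ if $d\ge2$. If $d=1$, the same bound holds where $|\Re\psi|$ is small, by \eqref{eq:psi}.
So in $\mathcal I_2$ the function $\psi$ stays at a distance from $2\pi\im\Z$ which is bounded from below. That is, $|R|\gtrsim|R_1|+|R_2|$.
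All time derivatives of $|R|^{p-1}R\,(1-\chi_0(|\psi|))$ are then $O(a^p)$. Integrating by parts in $t$,
\begin{align}\label{eq:I2}
|\mathcal I_2|\le C_nT^Ca^p\kappa^{-n}\quad\text{for all }n .
\end{align}

We turn to $\mathcal I_1$, and first show that $\xi$ is bounded on the support of the integrand.
For bounded $s$ and $x_1$ we have $\mu_jr_j=(\alpha^2T^2+\omega_jT|\xi|^2)^{1/2}+O(1)$, uniformly in $\xi$. By \eqref{eq:tail},
\[
\Re\psi=\frac{(\omega_1-\omega_2)T|\xi|^2}{\sum_j(\alpha^2T^2+\omega_jT|\xi|^2)^{1/2}}+O(1).
\]
Since $\omega_1\ne\omega_2$, the condition $|\psi|\le2$ forces $|\xi|\lesssim1$.

Since $\Omega\ne0$, \eqref{eq:psi} shows that for $T$ large we can use $(\psi,\xi)$ as coordinates on any fixed compact set of the variables $(s,x_1,\xi)$.
We have $|R|^{p-1}R=|R_1|^{p-1}R_1\,|1-e^\psi|^{p-1}(1-e^\psi)$, and $(1-e^\psi)/\psi$ is smooth and has no zeros for $|\psi|\le2$. Therefore
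\[
|\mathcal I_1|=a^pT^{-\frac{(p-1)(d-1)}2}\Big|\iint|\psi|^{p-1}\psi\,A(\psi,\xi)\,e^{\im\kappa^2\phi(\psi,\xi)}d\xi\,d\psi\Big|,
\]
where $\phi=s-\kappa^{-1}x_e$.
The amplitude $A$ is supported in a fixed compact set. As $T\to\infty$ it converges in $C^\infty$ to a function which does not vanish at $(0,0)$.
Since $\sqrt T/\kappa\to0$, solving \eqref{eq:psi} for $s$ gives
\[
\phi\to\frac1\Omega\Big(\Im\psi+\frac v{2(\mu_1+\mu_2)}\Big(\Re\psi-\frac{\omega_1-\omega_2}{2\alpha}|\xi|^2\Big)\Big)\quad\text{in }C^\infty_{\rm loc}.
\]

If $d\ge2$, the limit has exactly one critical point in $\xi$, namely $\xi=0$. It is nondegenerate because $v\ne0$ and $\omega_1\ne\omega_2$.
By stationary phase with parameters \cite[Section 7.7]{Hormander}, the integral in $\xi$ equals
\[
\kappa^{-(d-1)}\widetilde A(\psi)e^{\im\kappa^2\widetilde\phi(\psi)} .
\]
Here $\widetilde A$ is bounded in $C^\infty$, is supported in $|\psi|\le2$, and $|\widetilde A(0)|\gtrsim1$. The phase $\widetilde\phi$ converges in $C^\infty$ to a nonzero linear function.
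If $d=1$, the same is true with $\widetilde A=A$ and $\widetilde\phi=\phi$.
Lemma \ref{lem:zero}, with $\lambda_n=\kappa^2$, now yields
\[
|\mathcal I_1|\gtrsim a^pT^{-\frac{(p-1)(d-1)}2}\kappa^{-(d-1)-2(p+2)} .
\]
Together with \eqref{eq:I2}, this proves the proposition.
\end{proof}

\end{document}
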